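# The dual Danzer problem in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge3$. We prove that a subset of $\mathbb R^d$ with a bounded number of points in every convex body of volume one has density zero. This answers the dual Danzer problem in every dimension except two. In finite form, for every fixed $k$, any $n$ points of $[0,1]^d$ include $k$ whose convex hull has volume $o(1/n)$. For $d\ge4$ we save a power of $n$. We also construct, for every $d\ge2$, an explicit uniformly discrete set meeting every convex body whose volume exceeds a power of the logarithm of its diameter.

## 1. Introduction

Danzer asked whether a set of finite density in $\mathbb R^d$ can have *at least one* point in every convex body of volume one. The dual question is Problem 9 on p. 285 of Beck and Chen [4], and Problem 2 of Adiceam's survey [1].

> **Dual Danzer problem.** Suppose every convex body of volume one contains *at most* $M$ points of $D\subset\mathbb R^d$. Must $D$ have density zero?

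Solan, Solomon and Weiss [10], answering a question of Gowers, showed that such a set cannot also meet every convex body of volume one. Their inductive proof uses that hitting property at every step, so it does not apply to general sets of positive density.

The finite form of the question is Heilbronn's problem for $k$ points. Let $\Delta_{k,d}(n)$ be the least number such that any $n$ points of $[0,1]^d$ include $k$ whose convex hull has volume at most $\Delta_{k,d}(n)$. Cutting the cube into slabs gives
$$\Delta_{k,d}(n)\le 2k/n. \tag{1}$$

For triangles in the plane, Roth improved (1) (see [8]), and Cohen, Pohoata and Zakharov [5] proved $\Delta_{3,2}(n)\le n^{-7/6+o(1)}$. Schmidt [9] also considered quadrilaterals. Zakharov [13] proved $\Delta_{k,d}(n)=O_d(n^{-1.1})$ for $k$ up to $1.1d$. In the other direction, $\Delta_{k,d}(n)\ge c_{k,d}\,n^{-(k-1)/(k-d)}$ for $k>d$ [7]. As far as I know, there was no dimension in which $\Delta_{k,d}(n)=o(1/n)$ was known for all $k$.

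**Theorem 1.**

(a) *If $d\ge3$, $k\ge2$ and $n\ge n_0(k)$, then*
$$\Delta_{k,d}(n)\le \frac{k}{n(\log n)^{1/k}}.$$

(b) *There is an absolute constant $C$ such that, for all $d\ge4$ and $n\ge k\ge2$,*
$$\Delta_{k,d}(n)\le Ck^2\,n^{-1-400^{-k}}.$$

**Corollary 2.** *The dual Danzer problem has an affirmative answer for every $d\ge3$ and every $M$. More precisely, a ball of radius $T\ge2$ contains $O_{d,M}\big(T^d(\log T)^{-1/(M+1)}\big)$ points of $D$. If $d\ge4$, it contains $O_{d,M}(T^{d-c})$ points, where $c=c(M)>0$.*

Indeed, any $M+1$ points of $D$ have a convex hull of volume at least one. So if the ball contains $n>M$ points, then $(2T)^{-d}\le\Delta_{M+1,d}(n)$, and Theorem 1 applies.

Solan, Solomon and Weiss also showed that every $\varepsilon$-net for convex sets in $[0,1]^d$ has $\Omega(\log\log(1/\varepsilon))$ points in some convex set of volume $\varepsilon$. Since Theorem 1(b) is uniform in $k$, it removes the net hypothesis when $d\ge4$.

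**Corollary 3.** *If $d\ge4$ and $n$ is large, any $n$ points of $[0,1]^d$ include $\lfloor\frac17\log\log n\rfloor$ points in a convex set of volume at most $1/n$.*

Our second result is constructive. A set of finite density is a *dense forest* with visibility $V$ if every segment of length $V(\varepsilon)$ passes within $\varepsilon$ of it. Necessarily $V(\varepsilon)\ge c\,\varepsilon^{-(d-1)}$. Tsokanos [12] gave explicit forests within a factor $\log^{1+o(1)}(1/\varepsilon)$ of this bound, but they are not uniformly discrete. Kashkan [6] obtained the factor $\log(1/\varepsilon)$ by a random construction.

Adiceam, Solomon and Weiss [2] proposed finding forests that are at once explicit, uniformly discrete and nearly optimal. Alon's uniformly discrete planar forest [3] has visibility $\varepsilon^{-1}2^{O(\sqrt{\log(1/\varepsilon)})}$ and is not explicit. The explicit examples had visibility $\varepsilon^{-5-o(1)}$ in the plane [2], and no effective bound in higher dimensions [11].

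**Theorem 4.** *For every $d\ge2$, the set $Y\subset\mathbb R^d$ defined by formula (8) is uniformly discrete and meets every convex body $K$ with*
$$\operatorname{vol}K\ge C_d\big(\log(3+\operatorname{diam}K)\big)^{C_d}.$$
*In particular, $Y$ is a dense forest with visibility $\varepsilon^{-(d-1)}(\log(1/\varepsilon))^{O_d(1)}$ as $\varepsilon\to0$.*

Danzer's original problem and the planar dual problem are not settled here.

**Idea of the proof of Theorem 1.** We choose points $x_1,x_2,\dots$ at rapidly increasing scales around a point $x_0$, all close to one hyperplane through $x_0$. Tilting the hyperplane to pass through a new point hardly moves it near the earlier ones. This use of widely separated scales goes back to [10].

The difficulty is that a hyperplane through $x_0$ and $x_j$ may have no further points near it. When $d\ge3$, we can rotate it about the line $x_0x_j$, and a small random rotation retains enough points on average. When $d\ge4$, there is a two-parameter family of rotations. Roth's orthogonality of strips [8], the basis of the high–low method in [5], then shows that most rotations work.

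## 2. Preliminaries

By continuity, $\Delta_{k,d}(n)$ does not change if points are allowed to coincide. Forgetting a coordinate therefore gives $\Delta_{k,d+1}(n)\le\Delta_{k,d}(n)$. It suffices to prove (a) for $d=3$ and (b) for $d=4$, with distinct points. In Sections 2–4, $C$ and $c$ denote positive absolute constants.

Call an $n$-point set $S\subset[0,1]^d$ *$B$-regular* if
$$|S\cap K|\le B(1+n\operatorname{vol}K)\quad\text{for every compact convex }K\subset\mathbb R^d .$$

Let $B\ge k$, and suppose every $k$ points of $S$ have a convex hull of volume greater than $k/(Bn)$. Any $K$ can be sliced into at most $1+Bn\operatorname{vol}(K)/k$ convex pieces of volume at most $k/(Bn)$. Each piece has fewer than $k$ points, so $S$ is $B$-regular. This gives the following.

**Reduction.** *To prove $\Delta_{k,d}(n)\le k/(Bn)$, where $B\ge k$, it suffices to find in every $B$-regular set $k$ points whose convex hull has volume at most $1/(Bn)$.*

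From now on $S$ is $B$-regular. Given a base point $x_0\in S$ and $0<r\le1$, let $U_r$ be the multiset of directions
$$\frac{x-x_0}{|x-x_0|},\qquad x\in S,\quad 0<|x-x_0|\le r.$$
Put $n_r=nr^d$. For $\nu\in\mathbb R^d$ and $\lambda>0$, define
$$F_r(\nu,\lambda)=\frac{\#\{u\in U_r:|u\cdot\nu|\le\lambda\}}{n_r\lambda}.$$
This is the normalized density of $S$, at scale $r$, near the hyperplane $x_0+\nu^\perp$.

**Lemma 5.** *Let $|\nu|\ge1/2$, let $e$ be a unit vector with $|e\cdot\nu|\le1/4$, and let $\alpha>0$. Then*
$$\#\{u\in U_r:|u\cdot\nu|\le\lambda,\ |u\cdot e|\le\alpha\}\le B(1+Cn_r\lambda\alpha).$$
*In particular, $F_r(\nu,\lambda)\le CB$ whenever $n_r\lambda\ge1$.*

*Proof.* The corresponding vectors $z=x-x_0$ lie in the convex set
$$\{z:\ |z|\le r,\ |z\cdot\nu|\le\lambda r,\ |z\cdot e|\le\alpha r\}.$$
Since $|\nu\wedge e|\ge\sqrt3/4$, its volume is at most $C\lambda\alpha r^d$. For the last assertion, take $e\perp\nu$ and $\alpha=1$. ∎

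## 3. Dimension three: proof of Theorem 1(a)

Fix $k$, let $n$ be large in terms of $k$, and set
$$B=(\log n)^{1/k},\qquad L=\log B,\qquad m=\lceil BL^{2k}\rceil,\qquad h=k-1.$$

### The scales

For $0\le j\le h$, put $\tau_j=B^{-15(10m)^{h-j}}$. Summing a geometric series gives
$$\prod_{l=j+1}^h\tau_l^{\,m}\ge\tau_j^{1/5}.$$
Assign to each word $(i_1,\dots,i_h)\in\{1,\dots,m\}^h$ the radius $\prod_l\tau_l^{i_l}$.

A *block of level $j$* consists of all words with a given prefix $(i_1,\dots,i_j)$. If $\rho=\prod_{l=1}^j\tau_l^{i_l}$, then
$$\text{all radii of the block lie in }[\rho\tau_j^{1/5},\rho]. \tag{2}$$
In particular, every radius is at least $\tau_0^{1/5}=n^{-o(1)}$, because $(10m)^hL=(\log n)^{1-1/k+o(1)}$.

For a block $\mathcal B$ with smallest radius $r_{\min}$, define
$$\lambda(\mathcal B)=\frac{B^2}{n\,r_{\min}^3}.$$
Then $\lambda(\mathcal B)=n^{-1+o(1)}$, and $n_r\lambda(\mathcal B)\ge B^2$ for each radius $r$ of $\mathcal B$. Passing to a sub-block does not increase $\lambda(\mathcal B)$.

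Let $\Phi(\mathcal B,\nu,\lambda)$ be the average of $F_r(\nu,\lambda)$ over the words of $\mathcal B$.

### The induction

We construct blocks $\mathcal B_0\supset\dots\supset\mathcal B_h$ of levels $0,\dots,h$, vectors $\nu_0,\dots,\nu_h$ with $|\nu_0|=1$, and distinct points $x_0,\dots,x_h\in S$. Write $\rho_j$ for the number $\rho$ attached to $\mathcal B_j$, and put $\lambda_j=\lambda(\mathcal B_j)$ and $z_j=x_j-x_0$. We require:

1. $\Phi(\mathcal B_j,\nu_j,\lambda_j)\ge L^{-2j-1}$ for $j\ge0$;
2. $|\nu_j-\nu_{j-1}|\le4B^2\lambda_{j-1}$ for $j\ge1$;
3. $z_j\cdot\nu_j=0$ and $|z_j|\le\rho_j\tau_j$ for $j\ge1$.

Property 2 ensures that $|\nu_j|\ge1/2$ throughout.

**Start.** Fix one of the radii $r$, and tile space by cubes of side $r/2$. The cubes meeting $[0,1]^3$ have total volume at most $27$. Those with fewer than $n(r/2)^3/54$ points of $S$ therefore contain at most $n/2$ points altogether. As $n_r$ is large, at least half of the choices of $x_0$ have $|U_r|\ge cn_r$.

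For a uniformly random unit vector $\nu$ in $\mathbb R^3$, the event $|u\cdot\nu|\le\lambda_0$ has probability $\lambda_0$. Hence the mean of $\Phi(\mathcal B_0,\nu,\lambda_0)$ over $x_0$ and $\nu$ is at least $c/2\ge1/L$. Choose $x_0$ and $\nu_0$ satisfying property 1.

**Choosing the next point.** Suppose stage $j-1$ is complete, where $1\le j\le h$. Abbreviate
$$\nu=\nu_{j-1},\qquad\lambda=\lambda_{j-1},\qquad\delta=L^{-2j+1}.$$
The block $\mathcal B_{j-1}$ has $m$ sub-blocks of level $j$. At least two of them satisfy $\Phi(\,\cdot\,,\nu,\lambda)\ge\delta/2$. Otherwise Lemma 5 would give
$$\Phi(\mathcal B_{j-1},\nu,\lambda)\le\delta/2+CB/m<\delta.$$

Of two such sub-blocks, let $\mathcal B_j$ be the one with the smaller digit $i_j$. The other contains a radius $r\le\rho_j\tau_j$ with $F_r(\nu,\lambda)\ge\delta/2$. This accounts for at least $B^2\delta/2\ge k$ points, so one of them, $x_j$, has not been used before. It satisfies $|z_j|\le\rho_j\tau_j$, and its direction $w=z_j/|z_j|$ satisfies $|w\cdot\nu|\le\lambda$.

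**Rotating about it.** Put $\nu^*=\nu-(w\cdot\nu)w$, and choose a unit vector $e$ orthogonal to both $w$ and $\nu$. This is where the third dimension is needed. Every vector $\nu^*+te$ is orthogonal to $z_j$.

Choose $t$ at random in $[-3B^2\lambda,3B^2\lambda]$ with density
$$\frac1{N(\lambda+|t|)},\qquad N=2\log(1+3B^2)\le5L.$$
Let $r$ be a radius of $\mathcal B_j$, and consider the $u\in U_r$ with $|u\cdot\nu|\le\lambda$. By Lemma 5, at most $(C/B)n_r\lambda$ of them have $|u\cdot e|\le B^{-2}$.

For each of the others, put $\beta=|u\cdot e|\in[B^{-2},1]$. We have $|u\cdot\nu^*|\le2\lambda$ and $\lambda_j\le\lambda$. Thus the condition
$$|u\cdot(\nu^*+te)|\le\lambda_j$$
defines an interval of length $2\lambda_j/\beta$ contained in $[-3\lambda/\beta,3\lambda/\beta]$. The density there is at least $\beta/(4N\lambda)$, so the interval has probability at least $\lambda_j/(2N\lambda)$. Summing over $u$ gives
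$$\mathbb E\,F_r(\nu^*+te,\lambda_j)\ge\frac{F_r(\nu,\lambda)-C/B}{10L}.$$

Averaging over $\mathcal B_j$, we find $t$ for which $\nu_j=\nu^*+te$ satisfies
$$\Phi(\mathcal B_j,\nu_j,\lambda_j)\ge\frac{\delta/2-C/B}{10L}\ge\frac\delta{L^2}.$$
Also $|\nu_j-\nu|\le\lambda+3B^2\lambda$. Properties 1–3 hold at stage $j$.

### The volume

Let $R=\rho_h$. This radius belongs to every $\mathcal B_j$, so (2) gives $\rho_j\tau_j^{1/5}\le R\le\rho_j$. In particular, $|z_j|\le R$. By properties 2 and 3,
$$|z_j\cdot\nu_h|\le|z_j|\,|\nu_h-\nu_j|\le\rho_j\tau_j\cdot4kB^2\lambda_j\le\frac{4kB^4\tau_j^{2/5}}{n\rho_j^2}\le\frac{4k}{B^2nR^2},$$
where the last step uses $\tau_j\le B^{-15}$.

The $k$ points $x_0,\dots,x_h$ thus lie in a ball of radius $R$ and in a slab of width $Ck/(B^2nR^2)$. Their convex hull has volume at most $Ck/(B^2n)\le1/(Bn)$. The Reduction proves Theorem 1(a). ∎

## 4. Dimension four: proof of Theorem 1(b)

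For a two-dimensional subspace $E\subset\mathbb R^4$, write $v_E$ for the orthogonal projection of $v$ to $E$, and put $E(\Lambda)=\{t\in E:|t|\le\Lambda\}$.

**Lemma 6.** *Suppose that $|\nu|\ge3/4$ and $|\nu_E|\le1/8$, and that*
$$0<\lambda\le\mu,\qquad H\mu\le\Lambda\le1/16,\qquad n_r\lambda\ge H\ge1.$$
*If $t$ is uniform in $E(\Lambda)$, then*
$$\mathbb E\,|F_r(\nu+t,\lambda)-F_r(\nu+t,\mu)|^2\le CB^2H^{-1/5}.$$

*Proof.* Put $\alpha=H^{-1/5}$ and
$$\psi=\lambda^{-1}\mathbf 1_{[-\lambda,\lambda]}-\mu^{-1}\mathbf 1_{[-\mu,\mu]},\qquad \phi_u(t)=n_r^{-1}\psi\big(u\cdot(\nu+t)\big).$$
Then $\int\psi=0$ and $\int|\psi|\le4$. The difference to be estimated is $\sum_{u\in U_r}\phi_u(t)$.

For $t\in E(2\Lambda)$ and any unit vector $e\in E$, Lemma 5, applied with widths $\lambda$ and $\mu$, gives
$$\sum_u|\phi_u(t)|\le CB,\qquad\sum_{u:\,|u\cdot e|\le\alpha}|\phi_u(t)|\le CB\alpha. \tag{3}$$
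We may therefore discard the $u$ with $|u_E|\le\alpha$, at a pointwise cost of $CB\alpha$. We may also discard those with $|u\cdot\nu|>3\Lambda$, since their functions vanish on $E(2\Lambda)$. By Lemma 5, the remaining multiset $U$ has size at most $CBn_r\Lambda$.

Let $\chi$ be a $\Lambda^{-1}$-Lipschitz function on $E$ with $\mathbf 1_{E(\Lambda)}\le\chi\le\mathbf 1_{E(2\Lambda)}$. It suffices to prove
$$\Lambda^{-2}\sum_{u,v\in U}\int_E\phi_u\phi_v\chi\le CB^2\alpha. \tag{4}$$
We split the pairs according to $J=|\det(u_E,v_E)|$.

If $J\le\alpha^2$, then $|v\cdot e_u|\le\alpha$, where $e_u\in E$ is a unit vector orthogonal to $u_E$. Sum first over $v$ and then over $u$, using (3). These pairs, which include the diagonal, contribute at most $CB^2\alpha$ to (4).

If $J>\alpha^2$, the change of variables $t\mapsto(u\cdot t,v\cdot t)$ gives
$$\int_E\phi_u\phi_v=0,\qquad\int_E|\phi_u\phi_v|\le\frac{16}{Jn_r^2}.$$
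The product is supported in a parallelogram of diameter at most $4\mu/J$. Subtracting from $\chi$ its value at a point of that parallelogram, we get
$$\Big|\int_E\phi_u\phi_v\chi\Big|\le\frac{64\mu}{\Lambda J^2n_r^2}\le\frac{64}{H\alpha^4n_r^2}=\frac{64\alpha}{n_r^2}.$$
There are at most $(CBn_r\Lambda)^2$ pairs, so (4) follows. ∎

### Parameters

We may assume $k\ge5$, since $\Delta_{k,4}(n)=0$ otherwise. Put $B=n^{400^{-k}}$. We may also assume $B\ge\max(k,C_0)$ for a large absolute constant $C_0$, since otherwise (1) gives the theorem.

For $0\le j\le k$, define
$$H_j=B^{k\,50^{k-j}},\qquad r_j=H_0^{-(4^{k-j}-1)},\qquad\mu_j=\frac{2H_0}{n r_j^4},\qquad\Lambda_j=H_j\mu_j,\qquad\delta_j=4^{-j}B^{-5}.$$
Since $H_0^{4^{k+1}}=B^{4k\,200^k}\le n$, we have $nr_0^4\ge H_0^4$. It follows that
$$\Lambda_0\le2H_0^{-2},\qquad r_{j-1}=H_0^{-3}r_j^4,\qquad 3\Lambda_j\le\mu_{j-1}/2\quad(1\le j\le k). \tag{5}$$
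Directly from the definition of $F_r$,
$$F_r(\nu',\mu)\ge\tfrac12F_r(\nu,\mu/2)\quad\text{if }|\nu'-\nu|\le\mu/2. \tag{6}$$

Call a vector $\nu$ *$j$-good* if
$$F_{r_i}(\nu+s,\mu_j)\ge\delta_j\quad\text{for all }j\le i\le k\text{ and all }|s|\le3\Lambda_j.$$

**Lemma 7.** *Let $1\le j\le k$, and let $\nu^*\perp E$ with $|\nu^*|\ge7/8$. Suppose that for at least half of the $t\in E(\Lambda_{j-1})$, by area,*
$$F_{r_i}(\nu^*+t+s,\mu_{j-1})\ge\delta_{j-1}\quad\text{for all }j\le i\le k,\ |s|\le3\Lambda_j. \tag{7}$$
*Then $\nu^*+t$ is $j$-good for some $t\in E(\Lambda_{j-1})$.*

*Proof.* Choose a $(\mu_j/2)$-net $\mathcal N$ in the ball $\{|s|\le3\Lambda_j\}$ with $|\mathcal N|\le CH_j^4$. For each $s\in\mathcal N$ and $j\le i\le k$, apply Lemma 6 with
$$\nu=\nu^*+s,\quad r=r_i,\quad\lambda=\mu_j/2,\quad\mu=\mu_{j-1},\quad\Lambda=\Lambda_{j-1},\quad H=H_{j-1}.$$
Its hypotheses follow from (5) and from $n_{r_i}\mu_j/2\ge H_0$.

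By Chebyshev's inequality, the probability that any of the resulting differences exceeds $\delta_{j-1}/2$ in absolute value is at most
$$CkH_j^4\,B^2H_{j-1}^{-1/5}\delta_{j-1}^{-2}\le CB^{k+13}H_j^{-6}\le CB^{13-5k}<\tfrac12.$$
Here we used $H_{j-1}=H_j^{50}$, $H_j\ge B^k$ and $\delta_{j-1}^{-2}\le B^{k+10}$.

Hence some $t$ satisfying (7) has $F_{r_i}(\nu^*+t+s,\mu_j/2)\ge\delta_{j-1}/2$ for all these $i$ and all $s\in\mathcal N$. Now apply (6). ∎

### Choosing the base point

Let $e_1,\dots,e_4$ be the standard basis and take $E=\operatorname{span}(e_2,e_3)$. Fix $t\in E(\Lambda_0)$ and $1\le i\le k$. Put
$$\nu=e_1+t,\qquad r=r_i,\qquad\lambda=\mu_0/2,\qquad\beta=B^{-2}.$$

Tile space by congruent boxes with one side of length $\beta\lambda r/2$ parallel to $\nu$ and three sides of length $r/2$. The boxes have diameter at most $r$, and those meeting $[0,1]^4$ have total volume at most $81$. Call a box *light* if its number of points is less than $\beta n$ times its volume. At most $81\beta n$ points lie in light boxes.

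Suppose the box containing $x_0$ is not light. It then contains at least $B^{-4}n_r\lambda/16$ points $x$, each with $|(x-x_0)\cdot\nu|\le\beta\lambda r$. By regularity and $n_r\lambda\ge H_0$, at most
$$B(1+4\beta^4n_r\lambda)\le5B^{-7}n_r\lambda$$
of them are within $\beta r$ of $x_0$. The directions $u$ of the others satisfy $|u\cdot\nu|\le\lambda$. Therefore
$$F_{r_i}(e_1+t,\mu_0/2)\ge2B^{-5}.$$

As $81\beta k\le1/2$, for each $t$ at least half of the points $x_0$ satisfy this for all $i$. By Fubini's theorem, some $x_0$ satisfies it for all $i$ and at least half of the $t$. Fix that $x_0$.

By (5) and (6), the hypothesis of Lemma 7 holds with $j=1$ and $\nu^*=e_1$. We obtain a $1$-good vector $\nu_1$ with $|\nu_1-e_1|\le\Lambda_0$.

### Choosing the other points

Suppose $1\le j<k$ and $\nu_j$ is $j$-good. At least $\delta_jn_{r_j}\mu_j=2\delta_jH_0\ge k$ members $u$ of $U_{r_j}$ satisfy $|u\cdot\nu_j|\le\mu_j$. Choose a corresponding point $x_j$ not used before, and put
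$$z_j=x_j-x_0,\qquad w=z_j/|z_j|,\qquad\nu^*=\nu_j-(w\cdot\nu_j)w.$$
Choose a two-dimensional subspace $E$ orthogonal to $w$ and $\nu_j$. This is where the fourth dimension is needed.

For $t\in E(\Lambda_j)$ and $|s|\le3\Lambda_{j+1}$, the vector $\nu^*+t+s$ is within $3\Lambda_j$ of $\nu_j$. So (7), with $j+1$ in place of $j$, holds for every $t$. Lemma 7 gives a $(j+1)$-good vector $\nu_{j+1}$ with
$$z_j\cdot\nu_{j+1}=0,\qquad|\nu_{j+1}-\nu_j|\le2\Lambda_j.$$
By (5), all the vectors $\nu_j$ and $\nu^*$ stay within $3\Lambda_0$ of $e_1$, so the norm hypothesis of Lemma 7 holds at every step.

Finally, for $1\le j<k$, (5) gives
$$|z_j\cdot\nu_k|\le r_j|\nu_k-\nu_{j+1}|\le4r_j\Lambda_{j+1}\le\frac{8H_0^2r_j}{nr_{j+1}^4}=\frac8{H_0n}.$$
Thus $x_0,\dots,x_{k-1}$ lie in a unit ball and in a slab of width $C/(H_0n)$. Their convex hull has volume at most $1/(Bn)$. The Reduction proves Theorem 1(b). ∎

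## 5. An explicit uniformly discrete forest: proof of Theorem 4

This section is independent of the previous ones. Constants now depend on $d$.

We use Hermite's reduction theorem: a lattice in a Euclidean space of fixed dimension has a basis $(b_i)$ with $\prod\|b_i\|$ at most a constant times the covolume. Call such a basis *reduced*. Its dual basis satisfies $\|b_i\|\,\|b_i^*\|_*\le C$, where $\|\cdot\|_*$ is the dual norm. This has two consequences.

- For all real $a_i$, we have $\|\sum a_ib_i\|\ge c\max_i|a_i|\,\|b_i\|$.
- If the covolume is $\asymp1$ and all nonzero lattice vectors have length at least $c$, then $\|b_i\|\le C$. Hence all nonzero dual vectors have length at least $c'$.

### Lattices

Let $p$ be the least prime greater than $d!$, and let
$$f(X)=X(X-1)\cdots(X-d+1)+p.$$
All complex roots of $f$ have modulus greater than one, and $f(0)$ is prime. So $f$ is irreducible. By Hensel's lemma it has roots $\theta_1,\dots,\theta_d\in\mathbb Z_p$ that are distinct modulo $p$.

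Identify $\mathbb Z^d$ with the integer polynomials of degree less than $d$. For $e\in\mathbb Z_{\ge0}^d$, put $|e|=\sum e_j$ and
$$I_e=\{v\in\mathbb Z^d: v(\theta_j)\in p^{e_j}\mathbb Z_p\text{ for all }j\},\qquad L_e=p^{-|e|/d}I_e.$$
The Vandermonde matrix of the $\theta_j$ is invertible over $\mathbb Z_p$, so $L_e$ has covolume one.

For nonzero $v\in I_e$, the resultant of $f$ and $v$ is a nonzero multiple of $p^{|e|}$ of size at most $C|v|^d$. Hence nonzero vectors of $L_e$, and therefore of $L_e^*$, have length at least $c$.

**Lemma 8.** *Let $\|\cdot\|$ be a Euclidean norm whose unit ball has volume one and diameter at most $D$, where $D\ge2$. There is an $e$ with $\max e_j\le C\log D$ such that $\|v\|\ge c$ for all nonzero $v\in L_e$.*

*Proof.* Take a reduced basis of $\mathbb Z^d$ with $\|b_1\|\le\dots\le\|b_d\|$. Then $\prod\|b_i\|\asymp1$ and $\|b_d\|/\|b_1\|\le CD^d$.

The matrix $(b_i(\theta_j))$ is invertible over $\mathbb Z_p$. Reorder the $\theta_j$ so that its leading principal minors are units. In this order, set $e_i=\lfloor\log_p(\|b_d\|/\|b_i\|)\rfloor$. This sequence is nonincreasing.

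Let $v=\sum_{i\le s}a_ib_i\in I_e$ with $a_s\ne0$. Then $p^{e_s}$ divides $v(\theta_j)$ for all $j\le s$. The $s$-th leading minor is a unit, so $p^{e_s}$ divides $a_s$. Consequently
$$\|v\|\ge cp^{e_s}\|b_s\|\asymp\|b_d\|\asymp p^{|e|/d}.\qquad∎$$

### Separated regions that meet every long segment

Let $\varphi(x)=\operatorname{dist}(x,\mathbb Z^d)^2$ and $\kappa=1/(4d(d+1)^2)$. For $1\le j\le d$, put
$$V_j=\{x:\varphi(x)\in\kappa(j+d\mathbb Z)\}.$$
Since $\varphi$ is $\sqrt d$-Lipschitz, these sets are at mutual distance at least $3\sigma$, where $\sigma=\kappa/(3\sqrt d)$.

Every unit segment has a subsegment of length $1/(d+1)$ on which $\varphi$ is a monic quadratic in arclength. There $\varphi$ varies by at least $d\kappa$. So every unit segment meets every $V_j$.

For integers $s\ge0$ and $2^s\le i<2^{s+1}$, let $A_i=2^s(2i+1)+2^{2s+1}\mathbb Z$. These progressions are pairwise disjoint. Put
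$$X_i=\bigcup_{j=1}^d\{x\in V_j: x_j\in2A_i+[0,1]\}.$$
The sets $X_i$ are at mutual distance at least $3\sigma$. Each is invariant under $N_i\mathbb Z^d$, where $N_i=2^{2s+2}\le4i^2$.

Along a segment of length $\sqrt d\,(N_i+1)$, some coordinate $x_j$ traverses a whole interval of $2A_i+[0,1]$. That part of the segment has length at least one, so it meets $V_j$. Thus the segment meets $X_i$.

### The set

Let $e(1),e(2),\dots$ be the concatenation of the lexicographic lists of $\{0,\dots,m\}^d$ for $m=1,2,\dots$. With $Q_i=i^{2d+3}$, define
$$Y=\bigcup_{i\ge1}\ \bigcup_{q=1}^{Q_i}\Big\{y\in\frac{Q_i^2}{q}L_{e(i)}:\operatorname{dist}(y,X_i)\le\sigma\Big\}. \tag{8}$$

Points with different indices $i$ are at least $\sigma$ apart. Two distinct points with the same $i$ differ by a nonzero vector of $(Q_i^2/qq')L_{e(i)}$, which has length at least $c$. So $Y$ is uniformly discrete.

Let $K$ be as in Theorem 4. By John's theorem, $K\supset a+2R\mathcal E$, where $\mathcal E$ is a centred ellipsoid of volume one and $R\ge c(\operatorname{vol}K)^{1/d}\ge1$. Let $\|\cdot\|$ be the norm with unit ball $\mathcal E$, and put $D=\operatorname{diam}K+C_0$ with $C_0$ large.

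By Lemma 8 there is an index $i$ with
$$\log D\le i\le C(\log D)^{d+1}$$
such that, for $L=L_{e(i)}$, every nonzero $\eta\in L^*$ has $\|\eta\|_*\ge c$. Write $Q=Q_i$ and $N=N_i$. By taking $C_d$ large, we may assume that $R/Q^2$ exceeds any prescribed constant. Then $a+R\mathcal E$ contains a segment long enough to meet $X_i$, say at $x$. Note that $x+R\mathcal E\subset K$.

For a prime $q\le Q$, consider the lattice
$$\Gamma_q=\{(y,y-z): y\in(Q^2/q)L,\ z\in N\mathbb Z^d\}\subset\mathbb R^{2d},$$
with the norm $(\|u\|^2/R^2+|v|^2/\sigma^2)^{1/2}$ on pairs $(u,v)$. It suffices to find a point of some $\Gamma_q$ within distance one of $(x,x)$. Its first component $y$ then lies in $K$ and within $\sigma$ of $x+z\in X_i$, so $y\in Y\cap K$.

The dual lattice is
$$\Gamma_q^*=\{(\eta-\zeta,\zeta):\eta\in qQ^{-2}L^*,\ \zeta\in N^{-1}\mathbb Z^d\}.$$
Let $C_1$ bound the products $\|b_l\|\,\|b_l^*\|_*$ for reduced bases in dimension $2d$. Call a dual vector *short* if its dual norm is at most $dC_1$. A short vector has $|\zeta|\le C$ and $\|\eta-\zeta\|_*\le C/R$.

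There are at most $CN^d\le Ci^{2d}$ possibilities for $\zeta$. Since $R/Q^2$ is large, each allows at most one $\eta\in Q^{-2}L^*$, independently of $q$. This $\eta$ has $|\eta|\le CD^d$. If it is nonzero, it belongs to $qQ^{-2}L^*$ for at most $C\log(QD)\le Ci$ primes $q$.

Altogether this excludes at most $Ci^{2d+1}$ primes. Since $i$ is large and $Q=i^{2d+3}$, some prime $q\le Q$ is not excluded. For this $q$, every short dual vector has $\eta=0$, and is therefore orthogonal to $(x,x)$.

Write $(x,x)=\sum_{l=1}^{2d}t_lb_l$ in a reduced basis of $\Gamma_q$. If $b_l^*$ is short, then $t_l=0$. Otherwise $b_l$ has norm at most $1/d$. Rounding each $t_l$ to a nearest integer gives a lattice point within distance $2d\cdot\frac12\cdot\frac1d=1$ of $(x,x)$. So $Y$ meets $K$.

The visibility bound follows by taking $K$ to be the $\varepsilon$-neighbourhood of a segment. ∎

## References

1. F. Adiceam, *Around the Danzer problem and the construction of dense forests*, Enseign. Math. 68 (2022), 25–60; arXiv:2010.06756.
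2. F. Adiceam, Y. Solomon and B. Weiss, *Cut-and-project quasicrystals, lattices, and dense forests*, arXiv:1907.03501.
3. N. Alon, *Uniformly discrete forests with poor visibility*, Combin. Probab. Comput. 27 (2018), 442–448.
4. J. Beck and W. W. L. Chen, *Irregularities of Distribution*, Cambridge University Press, 1987.
5. A. Cohen, C. Pohoata and D. Zakharov, *Lower bounds for incidences*, Invent. Math. (2025).
6. K. Kashkan, *A new construction of forests with low visibility*, arXiv:2407.01633.
7. H. Lefmann, *Distributions of points and large convex hulls of $k$ points*, Proc. AAIM 2006.
8. K. F. Roth, *On a problem of Heilbronn, II*, Proc. London Math. Soc. (3) 25 (1972), 193–212.
9. W. M. Schmidt, *On a problem of Heilbronn*, J. London Math. Soc. (2) 4 (1972), 545–550.
10. O. Solan, Y. Solomon and B. Weiss, *On problems of Danzer and Gowers and dynamics on the space of closed subsets of $\mathbb R^d$*, arXiv:1510.07179.
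11. Y. Solomon and B. Weiss, *Dense forests and Danzer sets*, arXiv:1406.3807.
12. I. Tsokanos, *Danzer's problem, effective constructions of dense forests and digital sequences*, arXiv:2111.02773.
13. D. Zakharov, *Upper bounds for Heilbronn's triangle problem in higher dimensions*, Bull. London Math. Soc. (2024).
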